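\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{colonequals}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage{hyperref}
\hypersetup{colorlinks=true,urlcolor=blue,citecolor=blue,linkcolor=blue}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Griff}{Griff}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\aj}{aj}
\newcommand{\defi}[1]{\textsf{\textit{#1}}}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
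\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[Griffiths groups of Mumford fourfolds]{Griffiths groups of infinite rank on simple abelian fourfolds over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Griffiths groups in codimensions $2$ and $3$ have infinite rank for every Jacobian without complex multiplication in an explicit family of genus $4$ curves of Mumford type.  In particular, there are absolutely simple abelian varieties over $\Q$ whose Griffiths groups over $\Qbar$ have infinite rank.
\end{abstract}

\maketitle

\section{Introduction}

Homological and algebraic equivalence of cycles can differ by a group of infinite rank.  Clemens \cite{Clemens83} showed this for the very general quintic threefold, and Bardelli \cite{Bardelli89} and Nori \cite{Nori89} showed it for the very general abelian threefold.  Such theorems discard countably many subvarieties of the moduli space, so they say nothing about any variety defined over a number field.  This leaves the following question: can a \emph{simple} abelian variety \emph{over $\Qbar$} have a Griffiths group of infinite rank?  We show that it can.

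For a smooth projective variety $X$ over an algebraically closed subfield of $\C$, the \defi{Griffiths group} is
\[
  \Griff^c(X) \colonequals \CH^c(X)_{\mathrm{hom}}/\CH^c(X)_{\mathrm{alg}}.
\]
If $A$ is the Jacobian of a curve of genus $4$ and $C\subset A$ is an Abel--Jacobi image of the curve, the \defi{Ceresa class} \cite{Ceresa83} is
\[
  \kappa(A) \colonequals [C]-[-1]_*[C]\in\Griff^3(A).
\]
By the Torelli theorem, the principal polarization determines $C$ up to translation and $[-1]$, so it determines $\kappa(A)$ up to sign.

We work with the canonical curves $C_t$ of genus $4$ given in affine coordinates by
\begin{equation} \label{eqn:family}
  C_t\colon\quad 3y^3+t(t-1)\bigl(3a_t(x)y+b_t(x)\bigr)=0,
\end{equation}
where
\begin{align*}
  a_t(x) &\colonequals 5+6x+2tx^3+3tx^4,\\
  b_t(x) &\colonequals 9-2t+22tx+21tx^2+(18t-14t^2)x^3+t^2x^4+6t^2x^5+(6t^2-3t^3)x^6.
\end{align*}
Throughout, we omit the finitely many $t\in\C$ for which the canonical model is singular, and we put $J_t\colonequals\Jac(C_t)$.  This family was found by Bouchet--Hanselman--Pieper--Schiavone \cite{BHPS}, who proved that the $J_t$ trace out one of the Shimura curves of Mumford \cite{Mumford69}.  Consequently, either $J_t$ has complex multiplication (CM) or $\End(J_t)=\Z$.

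We first show that the Ceresa class is almost never torsion within an isogeny class.

\begin{theorem} \label{theorem:nontorsion}
Let $t\in\C$, and suppose that $J_t$ does not have CM.  Then $\kappa(J_{t'})$ has infinite order in $\Griff^3(J_{t'})$ for all but finitely many $t'\in\C$ such that $J_{t'}$ is isogenous to $J_t$.
\end{theorem}

Pushing these classes forward to $J_t$ gives our main result.

\begin{theorem} \label{theorem:main}
The following statements hold.
\begin{enumerate}[\upshape (a)]
\item For every $t\in\C$ such that $J_t$ does not have CM, the groups $\Griff^2(J_t)$ and $\Griff^3(J_t)$ have infinite rank.
\item For all but finitely many $t\in\Q$, the abelian fourfold $J_t$ over $\Q$ has $\End(J_{t,\Qbar})=\Z$, and the groups $\Griff^2(J_{t,\Qbar})$ and $\Griff^3(J_{t,\Qbar})$ have infinite rank.
\end{enumerate}
\end{theorem}

Over $\Qbar$, Harris \cite{Harris83b} and Bloch \cite{Bloch84} found a nontrivial class on the Jacobian of the Fermat quartic.  Schoen \cite{Schoen86} obtained infinite rank for elliptic modular threefolds, and Bertolini--Darmon--Lilienfeldt--Prasanna \cite{BDLP21} obtained it for products of Kuga--Sato varieties with powers of a CM elliptic curve.  Both constructions use cycles coming from complex multiplication.  For abelian fourfolds, Fakhruddin \cite{Fakhruddin96} proved that $\Griff^3$ has infinite rank in the very general case.  We know of no earlier example of a simple abelian variety over $\Qbar$ with a Griffiths group of infinite rank.

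Section~\ref{sec:normal} contains the complex geometry.  There we use Nori's idea of moving the Ceresa cycle by Hecke correspondences and telling the translates apart by their sign ambiguities.  In Section~\ref{sec:isogeny} we pass to an individual fibre, without trying to specialize linear independence.  If the rank were finite, then an open subgroup of the Galois group would fix all the classes.  This would force a single relation, with coefficients $\pm1$, at infinitely many points of the Shimura curve.  We bound the order of its Abel--Jacobi image uniformly, and a holomorphic section then has too many zeros.  Nekov\'a\v{r}--Schappacher \cite{NS99} use a uniform torsion bound in a similar way to show that almost all Heegner points have infinite order.

We do not treat the CM fibres, for the reason given in Remark~\ref{rmk:CM}.  Our argument also needs the Shimura curve to lie in the Torelli locus, so it does not apply to an arbitrary fourfold of Mumford type.

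\section{The Ceresa normal function on a Mumford curve}
\label{sec:normal}

In this section, all varieties are over $\C$.  The goal is Proposition~\ref{prop:discrete}.

\subsection*{The Shimura curve}

Let $F\colonequals\Q(\zeta_9)^+$, and let $B$ be a quaternion algebra over $F$ ramified at exactly two places, both real.  Mumford \cite{Mumford69} constructs a symplectic representation $V$ of $\Res_{F/\Q}\SL_1(B)$ over $\Q$ with
\[
  V_\C\simeq V_1\otimes V_2\otimes V_3,
\]
where $V_i$ is the standard representation of the $i$th factor of $\SL_2(\C)^3$.  Let $G\subset\Sp(V)$ be the image.  The factor $\SL_2(\R)$ at the split real place supplies a set $\D$ of polarized complex structures on $V_\R$.  It is a single $G(\R)^+$-orbit, isomorphic to the upper half-plane.

We use \cite[Theorem 1.1(ii)]{BHPS} in the following form.

\begin{proposition} \label{prop:BHPS}
After scaling the symplectic form, there is a self-dual lattice $L\subset V$ with the following properties.  For $\tau\in\D$, let $A_\tau$ be the principally polarized abelian fourfold $V_\R/L$ with complex structure $\tau$.  Then the closure $Y$ of $\{[J_t]\}_t$ in $\mathcal A_4$ is $\{[A_\tau]:\tau\in\D\}$.  The stabilizer $\Gamma$ of $\D$ in $\Sp(L)$ acts on $\D$ through a Fuchsian group containing the triangle group $\Delta(2,3,9)$.
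\end{proposition}

In particular $\Gamma\backslash\D$ is compact, and we fix a compact set $\Omega\subset\D$ with $\Gamma\Omega=\D$.  We say that $\tau$ is \defi{non-CM} if $A_\tau$ does not have CM.  All but countably many $\tau$ are non-CM.

Let $\theta\in\bigwedge^2L$ correspond to the symplectic form, and put
\[
  U\colonequals\textstyle\bigwedge^3L/(\theta\wedge L).
\]
The intermediate Jacobian for $1$-cycles on $A_\tau$ is the torus $\bigwedge^3L\otimes\R/\Z$ with a complex structure depending on $\tau$.  Its quotients $\mathcal J_\tau\colonequals U\otimes\R/\Z$ form a holomorphic family $\mathcal J\to\D$ of complex tori.  We write
\[
  \aj\colon\CH^3(A_\tau)_{\mathrm{hom}}\to\mathcal J_\tau
\]
for the Abel--Jacobi map followed by the projection.

\begin{lemma} \label{lem:nonCM}
Let $\tau\in\D$ be non-CM.
\begin{enumerate}[\upshape (a)]
\item We have $\End(A_\tau)=\Z$, and $A_\tau$ is the Jacobian of a smooth curve.
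\item If $\tau'\in\D$ and $A_{\tau'}\simeq A_\tau$, then $\tau'\in\Gamma\tau$.
\item The map $\aj$ factors through $\Griff^3(A_\tau)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The complexified Lie algebra of the Hodge group of $A_\tau$ is generated by the $\Aut(\C)$-conjugates of the complex structure $\tau$.  Each conjugate lies in one factor of $\mathfrak{sl}_2(\C)^3$, and $\Aut(\C)$ permutes the factors transitively.  So this Lie algebra is a sum of three conjugate reductive subalgebras of $\mathfrak{sl}_2(\C)$.  It is not abelian, since $\tau$ is non-CM.  Hence the Hodge group is $G$.

As $V$ is absolutely irreducible, we get $\End(A_\tau)=\Z$.  A point in the closure of the Torelli locus is a product of Jacobians, and $A_\tau$ is simple, so (a) follows.

By (a), the principal polarization on $A_\tau$ is unique.  An isomorphism as in (b) is therefore an element $\gamma\in\Sp(L)$ with $\gamma\tau=\tau'$.  Both Hodge groups equal $G$, so $\gamma$ normalizes $G$ and preserves $\D=G(\R)^+\tau$.  This proves (b).

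For (c), note that $\bigwedge^3V_\C$ contains
\[
  \Sym^3V_1\otimes\textstyle\bigwedge^3(V_2\otimes V_3)\simeq\Sym^3V_1\otimes V_2\otimes V_3,
\]
together with the two representations obtained by permuting the indices.  These are irreducible of dimension $16$ and pairwise nonisomorphic, so their sum maps isomorphically onto the $48$-dimensional space $U_\C$.  They are permuted transitively by $\Aut(\C)$, so $U_\Q$ is an irreducible Hodge structure.  It has level $3$, because $\theta\wedge V$ has level $1$.  The Abel--Jacobi image of the algebraically trivial cycles is a subtorus attached to a Hodge substructure of level at most $1$, and every such substructure maps to zero in $U_\Q$.
\end{proof}

\begin{lemma} \label{lem:maximal}
Let $\Sigma\subset\D$ be nonempty, closed, discrete, and stable under $\Gamma$.  If $g\in\Sp(V)(\Q)$ preserves both $\D$ and $\Sigma$, then $g\in\Gamma$.
\end{lemma}

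\begin{proof}
The set $\Sigma$ has more than one point, so its stabilizer in $\Aut(\D)$ is a Fuchsian group.  This group contains $\Delta(2,3,9)$, say with index $m$, so it has coarea $\pi/(9m)$.  The only coarea of a Fuchsian group below $\pi/12$ is $\pi/21$, hence $m=1$.  Thus $\gamma^{-1}g$ acts trivially on $\D$ for some $\gamma\in\Gamma$.  By Lemma~\ref{lem:nonCM}(a) it is a scalar, and so it is $\pm1\in\Gamma$.
\end{proof}

\subsection*{A hyperelliptic fibre}

The degenerations of \eqref{eqn:family} are studied in \cite{BHPS}.  We need only the one at $t=0$, and we include the short computation.

\begin{lemma} \label{lem:limit}
The stable limit of $C_t$ at $t=0$ is the smooth hyperelliptic curve
\[
  H\colon\quad v^2=h(z)\colonequals z\bigl(27(z^2-1)^4+64z^2\bigr).
\]
The monodromy $\delta$ of $H_1(C_t,\Z)$ around $t=0$ satisfies $\delta^2=-1$.
\end{lemma}

\begin{proof}
Substituting $t=s^2$, $x=1/(sz)$, and $y=w/z^2$ turns \eqref{eqn:family} into
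\begin{equation} \label{eqn:cubic}
  w^3-(1-s^2)\alpha w-\tfrac13(1-s^2)\beta=0,
\end{equation}
where $\alpha=3+2sP+s^2Q$ and $\beta=6+6sP+s^2R+s^3S-2s^4z^6$, with
\[
  P=3z^3+z,\qquad Q=5z^4,\qquad R=P^2+3Q-3,\qquad S=22z^5-14z^3.
\]
The discriminant of \eqref{eqn:cubic} is $(1-s^2)^2\bigl(4(1-s^2)\alpha^3-3\beta^2\bigr)$.  On expanding, the terms of order $0$, $1$, and $2$ in $s$ cancel, and we are left with
\begin{equation} \label{eqn:disc}
  (36PQ-4P^3-108P-36S)s^3+O(s^4)=-4h(z)s^3+O(s^4).
\end{equation}
The polynomial $f(u)=27(u-1)^4+64u$ satisfies $4f-(u-1)f'=64(3u+1)$, and we have $f(-1/3)=64$ and $f(0)=27$.  So $h(z)=zf(z^2)$ is squarefree, and $H$ has genus $4$.

At $s=0$ the cubic \eqref{eqn:cubic} is $(w-2)(w+1)^2$.  By Hensel's lemma, over the completion of $\C((s))(z)$ for the Gauss valuation it has a quadratic factor reducing to $(w+1)^2$.  The discriminant of this factor differs from \eqref{eqn:disc} by the square of a unit.  After adjoining $\sqrt s$, the Gauss valuation therefore has an extension to the function field of $C_t$ with residue field $\C(H)$.  Hence $H$ is the normalization of a component of the stable limit, and it is the whole limit because the genera agree.

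Finally, $\delta^2$ is the monodromy around $s=0$.  It fixes $z$ and $w$ and sends $s^{3/2}$ to $-s^{3/2}$, so by \eqref{eqn:disc} it acts on $H$ as the hyperelliptic involution.
\end{proof}

\subsection*{The normal function}

Let $\D^\circ\subset\D$ be the set of $\tau$ such that $A_\tau$ is the Jacobian of a smooth curve with trivial automorphism group.  This is a Zariski open condition on $Y$.  It holds at each non-CM point $[J_t]$, since $C_t$ is not hyperelliptic and $\End(J_t)=\Z$.  So $\D\smallsetminus\D^\circ$ is closed and discrete.

For $\tau\in\D^\circ$ there are two Abel--Jacobi curves $C\subset A_\tau$ up to translation, and $[-1]$ exchanges them.  The pairs $(\tau,C)$ form an unramified double cover of $\D^\circ$, namely its preimage in Torelli space.  Extend it to a branched double cover $\widetilde\D\to\D$, with branch locus $\Sigma$.  The group $\Gamma$ acts on $\widetilde\D$, with $-1$ acting as the deck transformation.  Put
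\[
  \nu(\tau,C)\colonequals\aj\bigl([C]-[-1]_*[C]\bigr)\in\mathcal J_\tau.
\]
Translating $C$ changes the Abel--Jacobi image by an element of $\theta\wedge V_\R$, so $\nu$ is well defined.  The deck transformation sends $\nu$ to $-\nu$.

\begin{lemma} \label{lem:nu}
The following statements hold.
\begin{enumerate}[\upshape (a)]
\item The set $\Sigma$ is nonempty; in particular, $\widetilde\D$ is connected.
\item The function $\nu$ extends to a holomorphic section of $\mathcal J$ over $\widetilde\D$.
\item There is no $N\geq1$ such that $N\nu$ vanishes identically.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:limit}, after a finite base change the family $C_t$ extends smoothly over a disc with central fibre $H$.  For a suitable marking, the period map sends this disc onto a neighbourhood of a point $\tau_0\in\D$.  The monodromy $\delta$ then fixes $\tau_0$ and preserves the germ of $\D$ there, so $\delta\in\Gamma$.  If $\tau_0\notin\Sigma$, then $\delta$ permutes the two points above $\tau_0$, and $\delta^2$ fixes both.  But $\delta^2=-1$ exchanges them.  This proves (a).

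The $A_\tau$ descend to an abelian scheme over $\Gamma'\backslash\D$, for a torsion-free subgroup $\Gamma'\subset\Gamma$ of finite index.  Over some finite cover $T$ of this projective curve, the generic fibre contains an Abel--Jacobi curve.  Its closure is flat over $T$, so we obtain a family of homologically trivial cycles over all of $T$.  Their Abel--Jacobi images vary holomorphically \cite{Griffiths68}.  Thus $\nu$ is holomorphic and has a limit at each puncture, which gives (b).

For (c) we use a theorem of Harris \cite[\S6]{Harris83a}.  On the Kuranishi space of a hyperelliptic curve of genus at least $3$, the section $\aj([C]-[-1]_*[C])$ vanishes along the hyperelliptic locus, and its derivative is injective on the normal space to that locus.  Near $H$, its zero set is therefore exactly the hyperelliptic locus.  The curves $C_t$ are not hyperelliptic, so $\nu$ takes nonzero values tending to $0$ as $t\to0$.  These values cannot all be killed by one integer.
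\end{proof}

\subsection*{Hecke translates}

Since $G(\Q)$ is dense in $G(\R)$, we may fix $g\in G(\Q)\cap G(\R)^+$ with $g\notin\Gamma$.  This element commensurates $\Gamma$, so we can write
\begin{equation} \label{eqn:cosets}
  \Gamma g\Gamma\cup\Gamma g^{-1}\Gamma=\Gamma g_1\sqcup\dots\sqcup\Gamma g_r.
\end{equation}
Choose $n\geq1$ with $ng_i^{-1}L\subset L$ for all $i$.  Then $\psi_i\colonequals ng_i^{-1}$ defines isogenies $A_{g_i\tau}\to A_\tau$.  It multiplies $\theta$ by $n^2$, so it also defines isogenies $\mathcal J_{g_i\tau}\to\mathcal J_\tau$, compatible with $\aj$.

\begin{proposition} \label{prop:discrete}
Let $N\geq1$.  Then only finitely many non-CM points $\tau\in\Omega$ satisfy one of the following conditions:
\begin{enumerate}[\upshape (i)]
\item $N\aj(\kappa(A_\tau))=0$; or
\item $N\aj\bigl(\psi_{i*}\kappa(A_{g_i\tau})\pm\psi_{j*}\kappa(A_{g_j\tau})\bigr)=0$ for some $i\neq j$ and some choice of sign.
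\end{enumerate}
\end{proposition}

\begin{proof}
We may discard the finitely many $\tau\in\Omega$ for which $\tau$ or some $g_i\tau$ lies outside $\D^\circ$.  By Lemma~\ref{lem:nu}, the zeros of $N\nu$ form a closed discrete subset of $\widetilde\D$.  Since $\Omega$ is compact, this settles (i).

Now fix $i\neq j$.  The double covers $g_i^*\widetilde\D$ and $g_j^*\widetilde\D$ of $\D$ have branch loci $g_i^{-1}\Sigma$ and $g_j^{-1}\Sigma$.  These sets are nonempty by Lemma~\ref{lem:nu}(a).  They are distinct by Lemma~\ref{lem:maximal}, because $g_ig_j^{-1}\notin\Gamma$.  So the normalized fibre product $\D_{ij}$ of the two covers is connected, with deck group $\{\pm1\}^2$.

Let $\nu_i$ and $\nu_j$ be the pullbacks of $\nu$ along the two maps $\D_{ij}\to\widetilde\D$, and put
\[
  \mu\colonequals\psi_i(\nu_i)+\psi_j(\nu_j).
\]
This is a holomorphic section of $\mathcal J$ over $\D_{ij}$.  Condition (ii) for this pair says that $N\mu$ vanishes at some point above $\tau$.  Suppose that $N\mu$ vanished identically.  Applying the deck transformation $(1,-1)$ and adding, we would get $2N\psi_i(\nu_i)=0$.  As $\psi_i$ is an isogeny, this contradicts Lemma~\ref{lem:nu}(c).  Hence the zeros of $N\mu$ form a closed discrete set, and only finitely many lie above $\Omega$.
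\end{proof}

\section{Ceresa classes in an isogeny class}
\label{sec:isogeny}

Fix a non-CM point $[A]\in Y$.  Choose a finitely generated field $K\subset\C$ and a model of $A$ over $K$.  Cycles are still taken over $\C$.

\subsection*{A uniform bound on torsion}

Automorphisms of $\C$ do not act on intermediate Jacobians, but they do act on the torsion points.  The next lemma records what we need from this action.

\begin{lemma} \label{lem:bloch}
Let $[A']\in Y$ be non-CM, and let $\sigma\in\Aut(\C)$ fix a field of definition of $A'$.  Suppose that $\sigma$ acts on the Tate module $\widehat T(A')\colonequals\prod_\ell T_\ell(A')$ as a scalar $u\in\widehat\Z^\times$.  If $z\in\Griff^3(A')$ is torsion, then
\[
  \aj(\sigma z)=u\aj(z).
\]
\end{lemma}

\begin{proof}
The group $\CH^3(A')_{\mathrm{alg}}$ is generated by images of Jacobians, so it is divisible.  We can therefore lift $z$ to a torsion class $\tilde z\in\CH^3(A')_{\mathrm{hom}}$.  Bloch \cite{Bloch79} defines a homomorphism
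\[
  \lambda\colon\CH^3(A')_{\mathrm{tors}}\to H^5_{\textup{\'et}}(A',\Q/\Z(3)).
\]
Its construction is algebraic, so it commutes with $\sigma$.  On homologically trivial classes it agrees with the Abel--Jacobi map, once the target is identified with the torsion of the intermediate Jacobian \cite[Proposition 3.7]{Bloch79}.

By the Weil pairing, the cyclotomic character of $\sigma$ is $u^2$.  So $\sigma$ acts on the target of $\lambda$ as the scalar $u^{-5}(u^2)^3=u$.  Hence $\aj(\sigma\tilde z)=u\aj(\tilde z)$, and we conclude by Lemma~\ref{lem:nonCM}(c).
\end{proof}

\begin{proposition} \label{prop:bound}
There is an integer $N\geq1$, depending only on $A$, with the following property.  Let $[A'],[A_1],[A_2]\in Y$ be isogenous to $A$, and let $\phi_k\colon A_k\to A'$ be homomorphisms for $k=1,2$.  If the class
\[
  z=\phi_{1*}\kappa(A_1)\pm\phi_{2*}\kappa(A_2)\in\Griff^3(A')
\]
is torsion, then $N\aj(z)=0$.
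\end{proposition}

\begin{proof}
By a theorem of Serre \cite[Th\'eor\`eme 3]{Wintenberger02}, there is an integer $c\geq1$ such that for every $u\in\widehat\Z^\times$ some $\sigma\in\Aut(\C/K)$ acts on $\widehat T(A)$ as $u^c$.  The theorem is stated there for number fields.  It extends to finitely generated fields, because the Galois image of $A$ contains that of any specialization.  Let $N$ be the least common multiple of the finitely many integers $m$ such that $(\Z/m\Z)^\times$ has exponent dividing $2c$.

Take $u$ and $\sigma$ as above.  Then $\sigma$ preserves every finite subgroup of $A$.  Writing $A'$, $A_1$, and $A_2$ as quotients of $A$, we obtain models over the fixed field of $\sigma$, and $\sigma$ acts on $\widehat T(A')$ as $u^c$.  Since $\End(A)=\Z$, each $\phi_k$ is a rational multiple of the quasi-isogeny given by the quotient maps, so it is defined over this field.  So are the principal polarizations, by uniqueness.  The Torelli theorem now gives $\sigma\kappa(A_k)=\pm\kappa(A_k)$, and therefore $\sigma^2z=z$.

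Lemma~\ref{lem:bloch}, applied to $\sigma^2$, shows that $(u^{2c}-1)\aj(z)=0$.  This holds for every $u\in\widehat\Z^\times$, so the order of $\aj(z)$ divides $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{theorem:nontorsion}}]
Take $A=J_t$.  Suppose that $J_{t'}$ is isogenous to $A$ and that $\kappa(J_{t'})$ is torsion.  Write $J_{t'}\simeq A_\tau$ with $\tau\in\Omega$.  Proposition~\ref{prop:bound}, with $\phi_1$ the identity and $\phi_2=0$, gives $N\aj(\kappa(A_\tau))=0$.  By Proposition~\ref{prop:discrete}(i), there are finitely many such $\tau$.  The map $t'\mapsto[J_{t'}]$ is nonconstant, so there are finitely many such $t'$.
\end{proof}

\subsection*{The Galois action on a Hecke orbit}

Let
\[
  Z\colonequals\bigl\{([A_\tau],[A_{g_i\tau}]):\tau\in\D,\ 1\leq i\leq r\bigr\}\subset\mathcal A_4\times\mathcal A_4.
\]
This set is a finite union of images of compact Riemann surfaces, so it is an algebraic curve.  It is symmetric by \eqref{eqn:cosets}.  We enlarge $K$ so that $Z$ is defined over $K$.

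Regard $Z$ as the edge set of a graph with vertex set $Y$, and let $\mathcal V$ be the connected component of $[A]$.  Its vertices are isogenous to $A$, so they are non-CM and algebraic over $K$.  By Lemma~\ref{lem:nonCM}(b), the neighbours of $[A_\tau]\in\mathcal V$ are the points $[A_{g_i\tau}]$.  The group $\Gal(\overline K/K)$ acts on the graph $\mathcal V$, with open stabilizers.  We call a vertex \defi{active} if its stabilizer moves one of its neighbours.

\begin{lemma} \label{lem:active}
The graph $\mathcal V$ has infinitely many active vertices.
\end{lemma}

\begin{proof}
We first check that $\mathcal V$ is infinite.  Its preimage in $\D$ is an orbit of the group generated by $\Gamma$ and $g$.  If $\mathcal V$ were finite, this orbit would be closed and discrete, and Lemma~\ref{lem:maximal} would give $g\in\Gamma$.

Suppose now that only finitely many vertices are active.  Choose a finite extension $K'/K$ such that $\Gal(\overline K/K')$ fixes every neighbour of every active vertex.  If this group fixes a vertex, then it fixes all neighbours of that vertex, whether or not the vertex is active.  It fixes $[A]$, so it fixes every vertex of $\mathcal V$.

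Let $[A']\in\mathcal V$.  The isogeny $A\to A'$ of least degree is unique up to sign, so its kernel depends only on the point $[A']$.  This kernel is therefore defined over $K'$.  We obtain infinitely many nonisomorphic principally polarized abelian varieties over $K'$, all isogenous to $A$ over $K'$.  This contradicts Faltings' theorem that an isogeny class over a finitely generated field of characteristic zero is finite \cite[Chapter VI]{FW84}.
\end{proof}

\subsection*{Infinite rank}

An isogeny induces an isomorphism on Griffiths groups tensored with $\Q$, so we can push forward rational classes along quasi-isogenies.  For $y=[A']\in\mathcal V$, there is a quasi-isogeny $\phi_y\colon A'\to A$ which preserves the symplectic forms on rational homology.  It is unique up to sign, since $\End(A)=\Z$.  Put
\[
  \kappa_y\colonequals\phi_{y*}\kappa(A')\in\Griff^3(A)\otimes\Q.
\]
This class is well defined up to sign, and by uniqueness
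\begin{equation} \label{eqn:equivariant}
  \sigma\kappa_y=\pm\kappa_{\sigma y}\qquad\text{for all }\sigma\in\Aut(\C/K).
\end{equation}

\begin{proposition} \label{prop:infinite}
The span $W\subset\Griff^3(A)\otimes\Q$ of the classes $\kappa_y$, for $y\in\mathcal V$, has infinite dimension.
\end{proposition}

\begin{proof}
Suppose that $W$ has finite dimension.  After enlarging $K$, we may assume that $W$ has a basis represented by cycles defined over $K$.  Then $\Aut(\C/K)$ acts trivially on $W$, so \eqref{eqn:equivariant} becomes
\begin{equation} \label{eqn:constant}
  \kappa_{\sigma y}=\pm\kappa_y.
\end{equation}

Let $x$ be an active vertex for this field $K$, and write $x=[A_\tau]$ with $\tau\in\Omega$.  Two distinct neighbours $y=[A_{g_i\tau}]$ and $y'=[A_{g_j\tau}]$ of $x$ are conjugate over $K$.  Thus $i\neq j$, and $\kappa_y=\pm\kappa_{y'}$ by \eqref{eqn:constant}.  We have $n\phi_x^{-1}\phi_y=\pm\psi_i$ and $n\phi_x^{-1}\phi_{y'}=\pm\psi_j$.  Pushing forward along $n\phi_x^{-1}$, we find that
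\[
  z=\psi_{i*}\kappa(A_{g_i\tau})\pm\psi_{j*}\kappa(A_{g_j\tau})
\]
is torsion in $\Griff^3(A_\tau)$ for some choice of sign.

By Proposition~\ref{prop:bound} we have $N\aj(z)=0$, with $N$ independent of $x$.  By Proposition~\ref{prop:discrete}(ii), there are finitely many possibilities for $\tau$, hence for $x$.  This contradicts Lemma~\ref{lem:active}.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{theorem:main}}]
Take $A=J_t$.  Proposition~\ref{prop:infinite} gives (a) in codimension $3$.

For codimension $2$, we use Beauville's decomposition $\CH^c(A)\otimes\Q=\bigoplus_s\CH^c_{(s)}(A)$ \cite{Beauville86}.  The map $[-1]_*$ acts on $\CH^c_{(s)}$ as $(-1)^s$, and $\CH^c_{(s)}$ is homologically trivial for $s\neq0$.  The Fourier transform gives isomorphisms $\CH^c_{(s)}\simeq\CH^{4-c+s}_{(s)}$ which respect algebraic equivalence.  In codimension $3$ only $0\leq s\leq3$ occurs.  Moreover $\CH^3_{(3)}\simeq\CH^4_{(3)}$ is algebraically trivial, since the latter consists of zero-cycles of degree $0$.  As $[-1]_*$ acts on $W$ as $-1$, the space $W$ lies in the image of $\CH^3_{(1)}$.  The Fourier transform therefore embeds $W$ in $\Griff^2(A)\otimes\Q$, which completes (a).

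For (b), the space $\mathcal A_4$ has only finitely many CM points of bounded degree \cite{Tsimerman18}.  So for all but finitely many $t\in\Q$ the Jacobian $J_t$ does not have CM, and then $\End(J_{t,\Qbar})=\Z$ by Lemma~\ref{lem:nonCM}(a).  The classes $\kappa_y$ and their Fourier transforms are represented by cycles over $\Qbar$.  Classes that are independent over $\C$ are also independent over $\Qbar$, so (b) follows.
\end{proof}

\begin{remark} \label{rmk:CM}
At a CM point, the Hodge structure $U_\Q$ has a nonzero substructure of level $1$, so the proof of Lemma~\ref{lem:nonCM}(c) fails.  A class that is torsion in the Griffiths group then need not have torsion image in $\mathcal J_\tau$, and our argument gives no information.
\end{remark}

\end{document}
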